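# Counting Colored Random Triangulations with Any Number of Colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count properly $q$-colored planar triangulations with an independent weight for the vertices of each color. The generating functions are characterized by an explicit quadratic differential system. Its solution is the known tricoloring formula when $q=3$, and it reduces to Tutte's chromatic equation when the weights are equal. The system follows from a more general result: the free energy of the Potts model on planar maps of bounded face degree, with arbitrary magnetic fields, satisfies the WDVV associativity equations. We deduce that all these generating functions, including that of properly colored $k$-gonal tessellations, are differentially algebraic.

## 1. Introduction

Colored random planar maps have been counted in two rather different situations. In the first, the coloring is essentially forced by the map, and each color can be given its own weight. Vertex-tricolored triangulations were counted in this way by Di Francesco, Eynard and Guitter [1]. Bouttier, Di Francesco and Guitter [2] rederived their formula with trees and extended it to cyclically colored $k$-gonal tessellations.

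In the second situation a map has many colorings, and the problem is harder. Tutte [3] found a differential equation for properly $q$-colored triangulations. The $q$-state Potts model was then studied with matrix integrals and loop models [4,5]. Bernardi and Bousquet-Mélou [6] proved that its generating function is differentially algebraic, for triangulations and for unrestricted planar maps. Explicit solutions are known for three-state triangulations [7] and for properly three-colored quadrangulations [8]. The results of Refs. [3,6–8] give the same weight to all colors. Unequal weights, that is magnetic fields, are classical for $q=2$ [9].

In this paper we allow any number of colors together with an independent weight for each of them. The main observation is that the generating function obeys the Witten–Dijkgraaf–Verlinde–Verlinde (WDVV) equations [10], once one auxiliary parameter per color is introduced. Tutte's equation turns out to be the WDVV equation in three variables.

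Section 2 sets up the problem, recalls the two solved cases and states the results. Section 3 proves them by expanding the generating function over trees of simpler maps. Section 4 gives an extension to indeterminate $q$ and some remarks. A matrix model computation used in the proof is carried out in Appendix A.

## 2. Generalities

### 2.1. The problem

We consider triangulations of the sphere, with multiple edges allowed, whose vertices carry colors $1,\dots,q$ such that adjacent vertices have different colors. A vertex of color $a$ has weight $x_a$. A triangulation is rooted by choosing an oriented edge. We write

$$\sigma=\sum_a x_a,\qquad \partial_a=\frac{\partial}{\partial x_a},\qquad D=\sum_a x_a\partial_a .$$

Let $H_a(x_1,\dots,x_q)$ count the rooted colored triangulations whose root edge starts at a vertex of color $a$. As in Ref. [3] we include the map made of a single edge, which contributes $x_a(\sigma-x_a)$. The sum $H=\sum_aH_a$ begins with

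$$H=2\sum_{a<b}x_ax_b+6\sum_{a<b<c}x_ax_bx_c\,(1+x_a+x_b+x_c)+96\sum_{a<b<c<d}x_ax_bx_cx_d+\cdots \tag{2.1}$$

### 2.2. Three colors, or equal weights

For $q=3$ the three types of edges are equally numerous, and the result of Refs. [1,2] reads

$$H_a=x_a(\sigma-x_a)+2U_1U_2U_3(1-U_1-U_2-U_3),\qquad U_a\Big(1-\sum_{b\ne a}U_b\Big)=x_a . \tag{2.2}$$

For any $q$, the series $h(t)=H(t,\dots,t)$ satisfies Tutte's equation [3,6]

$$2q^2(1-q)t+(qt+10h-6th')h''+q(4-q)(20h-18th'+9t^2h'')=0. \tag{2.3}$$

### 2.3. Any number of colors with arbitrary weights

Our first result covers both cases.

**Theorem 1.** *For every $q$ and every $a=1,\dots,q$,*

$$\begin{aligned}D\partial_aH={}&2(\sigma-x_a)+(3D-4)(3D-5)(H-4H_a)\\&+\sum_{b=1}^q\Big[2(\partial_a\partial_bH)\,(3D-5)H_b+3(\partial_bH)(D\partial_aH_b)-3(D\partial_bH)(\partial_aH_b)\Big].\end{aligned} \tag{2.4}$$

*With $H=\sum_aH_a$, this system has only one solution in power series such that each $H_a$ is divisible by $x_a$ and has no term of degree less than two.*

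The proof turns (2.4) into an explicit recursion on the number of vertices.

### 2.4. Arbitrary faces and the Potts model

Fix $k\ge3$ and put $r=k-1$. Let $P(y)$ be a monic polynomial of degree $r$ with no term in $y^{r-1}$. Its divided differences are denoted $P[y_1,\dots,y_d]$, so that $P[y,y']=(P(y)-P(y'))/(y-y')$.

Each color now has three parameters $x_a,y_a,\gamma_a$. We consider planar maps with face degrees between $3$ and $k$, with colorings that need not be proper, and the following weights:

- $x_a$ for a vertex of color $a$;
- $1/P[y_a,y_b]$ for an edge between colors $a\neq b$;
- $w_a=\gamma_a/(1+\gamma_aP'(y_a))$ for an edge with both ends of color $a$;
- $-P[y_{a_1},\dots,y_{a_d}]$ for a face whose corners have colors $a_1,\dots,a_d$.

Apart from $w_a$, these are the weights of generalized Kontsevich graphs [11,12]. Let $T$ be the sum over unrooted colored maps of their weight divided by their number of automorphisms. It is a power series in the $x_a$, since such a map with $v$ vertices has at most $3v-6$ edges.

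The *Potts model* has a weight $x_a$ per vertex of color $a$, a weight $\nu_a$ per monochromatic edge of color $a$, and a weight $g_d$ per face of degree $d$, with $3\le d\le k$ and $g_k\ne0$. It is a special case of the above. Indeed, choose $b$ with $g_kb^k=-1$ and set

$$y_a=y,\qquad w_a=\nu_a/b^2,\qquad P(y+u)=b^2u-\sum_{d}g_db^du^{d-1}, \tag{2.5}$$

where $y$ is fixed by the vanishing of the subleading coefficient of $P$. The powers of $b$ cancel between edges and faces. Proper colorings correspond to $\nu_a=0$.

To state the general result we need suitable coordinates. Let $V'=P$, and define $\mathcal L(\lambda)=\lambda y-V(y)$ where $\lambda=P(y)$. For one choice of the constant term of $V$, the expansion at infinity has the form

$$\mathcal L(\lambda)=\frac rk\lambda^{k/r}+\sum_{\alpha=1}^{r-1}s_\alpha\lambda^{\alpha/r}+O(\lambda^{-1/r}). \tag{2.6}$$

The $s_\alpha$ are related to the coefficients of $P$ by a triangular polynomial change of variables. Differentiating (2.6) gives $\partial V/\partial s_\alpha=-B_\alpha$, where $B_\alpha=(P^{\alpha/r})_+$ and $(\ )_+$ is the polynomial part at infinity. Let $F_0(s)$ be the quasi-homogeneous polynomial such that

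$$\frac{\partial^3F_0}{\partial s_\alpha\partial s_\beta\partial s_\kappa}=-\sum_{P'(c)=0}\frac{B_\alpha'(c)B_\beta'(c)B_\kappa'(c)}{P''(c)} . \tag{2.7}$$

This is the classical $A_{r-1}$ potential [10]. Its existence is also shown in Appendix A. We complete $T$ into the free energy

$$\begin{aligned}F={}&F_0(s)-\sum_ax_a\Big(V(y_a)+\frac{\gamma_a}2P(y_a)^2\Big)+\frac12\sum_ax_a^2\log\frac{x_a}{1+\gamma_aP'(y_a)}\\&-\sum_{a<b}x_ax_b\log P[y_a,y_b]+T .\end{aligned} \tag{2.8}$$

At fixed $\gamma$, we regard $F$ as a function of the $2q+k-2$ variables

$$(\theta_i)=(x_a,\ m_a,\ s_\alpha),\qquad m_a=y_a+\gamma_aP(y_a).$$

Indices on $F$ denote derivatives in these variables. Let $\eta$ be the constant symmetric matrix whose nonzero entries are

$$\eta_{x_am_a}=1,\qquad \eta_{s_\alpha s_{r-\alpha}}=-\alpha(r-\alpha)/r ,$$

and let $\eta^{ij}$ denote the entries of its inverse.

**Theorem 2.** *For all $q$, $k$ and $\gamma$, the function $F$ satisfies the WDVV equations*

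$$\sum_{u,v}F_{iju}\,\eta^{uv}F_{vln}=\sum_{u,v}F_{ilu}\,\eta^{uv}F_{vjn}\qquad\text{for all } i,j,l,n. \tag{2.9}$$

**Theorem 3.** *For all $q$ and $k$, and all weights $x_a,\nu_a,g_d$ (numbers or indeterminates), the rooted and unrooted Potts generating functions, with an extra weight $t$ per vertex, are differentially algebraic. That is, each satisfies a nontrivial polynomial differential equation in $t$.*

## 3. Solution

### 3.1. Trees of maps

We first express $F$ through two simpler free energies. The idea of decoupling the colors by an external field integral goes back to Kazakov [4].

Let $X$ be a Hermitian matrix divided into blocks of sizes $N_1,\dots,N_q$, and let $\Lambda=\bigoplus_a\Lambda_a$ be Hermitian and block diagonal. Put $x_a=\hbar N_a$ and

$$Z=e^{F_0/\hbar^2}\int dX\,d\Lambda\ \exp\frac1\hbar\Big[\mathrm{Tr}\big(\Lambda X-V(X)\big)+\sum_a\mathrm{Tr}\Big(\frac{\gamma_a}2\Lambda_a^2-m_a\Lambda_a\Big)\Big]. \tag{3.1}$$

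The integral stands for its Feynman expansion around the stationary point $X=\bigoplus y_a$, $\Lambda_a=P(y_a)$, for generic real parameters. For imaginary $\hbar$ this is the stationary phase expansion of a convergent integral with a smooth cutoff, so the two integrations may be done in either order. We ignore normalization constants, which only add to $\hbar^2\log Z$ a quadratic form in $x$ with constant coefficients.

*Integrating over $\Lambda$ first* gives $\prod_a\gamma_a^{-N_a^2/2}\exp\big(-\mathrm{Tr}(X_{aa}-m_a)^2/2\hbar\gamma_a\big)$. For any diagonal matrix $\mathrm{diag}(y_i)$, the term of order $d$ in $A$ of $\mathrm{Tr}\,V(\mathrm{diag}(y_i)+A)$ is

$$\frac1d\sum P[y_{i_1},\dots,y_{i_d}]\,A_{i_1i_2}\cdots A_{i_di_1}. \tag{3.2}$$

The propagator is therefore $\hbar/P[y_a,y_b]$ in an off-diagonal block and $\hbar w_a$ in a diagonal block. The duals of the planar diagrams are the maps counted by $T$. The stationary value and the Gaussian determinant supply the other terms of (2.8), except one. The planar part of $\hbar^2\log Z$ is thus $F-\frac12\sum x_a^2\log x_a$.

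*Integrating over $X$ first* gives a function of the eigenvalues $\lambda_i=P(y_i)$ of $\Lambda$, that is, of the measure $\rho=\hbar\sum_i\delta_{\lambda_i}$. By (3.2), including the prefactor, this function is $\exp\hbar^{-2}(K+O(\hbar^2))$, where

$$K(\rho,s)=F_0+\int\mathcal L\,d\rho-\frac12\iint\log P[y,y']\,d\rho\,d\rho'+\sum_{v\ge3}\frac1{v!}\int K_v\,d\rho^{\otimes v}. \tag{3.3}$$

Here $K_v(y_1,\dots,y_v)$ is the sum over planar maps with $v$ labeled vertices. Every edge, loops included, has weight $1/P[y_i,y_j]$, and faces are weighted as in Section 2.4.

Fix generic reference values of $(m,s,\gamma)$ and treat the deviations from them as formal variables. Let $\lambda_a^0$ be the reference value of $P(y_a)$. Taylor expansion makes $K$ a power series in the deviation of $s$ and in the moments

$$p_{a,j}=\hbar\,\mathrm{Tr}(\Lambda_a-\lambda_a^0)^j,\qquad j\ge0 .$$

The remaining integral consists of $q$ one-matrix models coupled only through products of traces. Let $M(x;f)$ be the planar free energy of one matrix of size $x/\hbar$ with weight $\exp(\mathrm{Tr}f/\hbar)$. We include in $M$ the stationary value, the Gaussian determinant and an extra term $\frac12x^2\log x$.

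Absorb into the one-matrix weights the part of $K$ that is linear in $p$, taken at the reference point, and expand in the rest. Then $\log Z$ is a sum over connected bipartite graphs. A black vertex is a product of traces, of order $\hbar^{-2}$. A white vertex of degree $d$ is a joint cumulant of $d$ moments in one of the $q$ models. At leading order it equals $\hbar^{2d-2}$ times a $d$-th derivative of $M$.

Each order of this expansion has finitely many terms. Indeed, univalent black vertices vanish at the reference point, and white vertices are $O(x)$, with an order in the formal variables that tends to infinity with the indices $j$.

A graph with $c$ independent cycles is of order $\hbar^{2c-2}$. The planar part is therefore the sum over trees. As usual, a sum over trees is the stationary value of the corresponding action:

$$F=\operatorname*{stat}_{p,\tau}\mathcal A,\qquad \mathcal A=K(p,s)-\sum_{a,j}\tau_{a,j}\,p_{a,j}+\sum_aM(x_a;f_a), \tag{3.4}$$

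$$f_a(\lambda)=\sum_j\tau_{a,j}(\lambda-\lambda_a^0)^j-m_a\lambda+\frac{\gamma_a}2\lambda^2 .$$

The stationarity conditions $\tau=\partial K/\partial p$ and $p=\partial M/\partial\tau$ are the recursions for planted trees. They have a unique formal solution, because $\partial M/\partial\tau=O(x)$.

### 3.2. Three marks

Three marks on a tree single out one vertex, where the paths between them meet. Accordingly, the third differential of $F$ splits into one contribution from $K$ and one from each color. We now show that each contribution is a short sum of cubes. We work over an algebraic closure of the fraction field of our power series.

**Lemma.** *As a cubic form in the variations of $(\theta,\gamma)$, the third differential of $F$ is a sum of $2q+k-2$ cubes of linear forms:*

$$d^3F=\sum_{c=1}^{2q+k-2}\ell_c^{\,3}. \tag{3.5}$$

*Proof.* Let $J_i$ be the derivative of the stationary point $(p,\tau,\theta,\gamma)$ with respect to one of the parameters $(\theta,\gamma)$. Then $F_{ij}=d^2\mathcal A(J_i,J_j)$. The derivatives of $J_i$ have components only along $(p,\tau)$. Differentiating the stationarity conditions shows that $d^2\mathcal A(\cdot,J_j)$ vanishes on such vectors. Hence

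$$F_{ijl}=d^3\mathcal A(J_i,J_j,J_l).$$

The term $\sum\tau p$ has no third derivative, and the arguments of $K$ and $M$ in (3.4) are linear in $(p,\tau,\theta,\gamma)$. It suffices to show that $d^3K$ is a sum of $k-2$ cubes and that $d^3M$ is a sum of two cubes. The first statement is proved in Appendix A.

For the second, we use the classical two-point functions of the planar one-matrix model [13]. Write its cut as $[S-2\sqrt R,S+2\sqrt R]$. For a variation $\varphi$ of $f$, put $\varphi_n=[z^n]\,\varphi\big(S+\sqrt R(z+z^{-1})\big)$. Then

$$\partial_x^2M=\log R+\text{const},\qquad \partial_x\partial_\varphi M=\varphi_0,\qquad \partial_\varphi\partial_\psi M=\sum_{n\ge1}n\,\varphi_n\psi_n . \tag{3.6}$$

All second derivatives depend only on $R$ and $S$. A variation fixing $R$ and $S$ therefore lies in the kernel of $d^3M$.

Let $\partial_*$ be the variation $\varphi(\lambda)=\lambda$. By (3.6), $\partial_x\partial_*M=S$ and $\partial_*^2M=R$, so that $\partial_*S=R_x$ and $\partial_*R=RS_x$. The Jacobian of $(R,S)$ along $(\partial_x,\partial_*)$ is $R_x^2-RS_x^2$. It is invertible, because $R$ vanishes exactly to first order at $x=0$. So any variation equals some $u\partial_x+v\partial_*$ modulo the kernel, with $u,v$ linear in the variation. On this vector $d^3M$ takes the value

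$$\frac{R_x}R(u^3+3Ruv^2)+S_x(3u^2v+Rv^3)=\sum_\pm\frac12\Big(\frac{R_x}R\pm\frac{S_x}{\sqrt R}\Big)\big(u\pm\sqrt R\,v\big)^3 .\qquad\square$$

The number of cubes in (3.5) equals the number of variables $\theta_i$. Such a match is a known route to the WDVV equations [10,14], and we follow it.

*Proof of Theorem 2.* Consider the vector field

$$e=\frac{\partial}{\partial s_1}-\sum_a\gamma_a\frac{\partial}{\partial m_a},$$

whose coefficients do not depend on $\theta$. We have $\partial V/\partial s_1=-y$ and $\partial P/\partial s_1=-1$. Hence $e$ fixes every $y_a$ and every weight of Section 2.4, and (2.8) gives

$$eF=\frac{\partial F_0}{\partial s_1}+\sum_ax_am_a .$$

For $\kappa=1$, the right side of (2.7) is $-[y^{-1}]\,B_\alpha'B_\beta'/P'$. Replacing each $B_\alpha$ by $P^{\alpha/r}$ changes this fraction by $O(y^{-3})$, so the coefficient equals $-\frac{\alpha\beta}r\delta_{\alpha+\beta,r}$. Thus $eF_{ij}=\eta_{ij}$.

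Restricting (3.5) to variations of $\theta$, we obtain $\eta=\sum_c\ell_c(e)\,\ell_c^2$. Since $\eta$ is nondegenerate, the $\ell_c$ form a basis of linear forms, and every $\ell_c(e)$ is nonzero. In the dual basis, the matrix

$$C_l=\eta^{-1}\,(F_{lij})_{i,j}$$

is diagonal, with eigenvalues $\ell_c(\partial/\partial\theta_l)/\ell_c(e)$. The $C_l$ therefore commute, which is (2.9). The coefficients of this identity are rational in the parameters, so it extends from generic values to all values where they are defined, including $\gamma=0$. $\square$

### 3.3. Generating functions for triangulations

We now prove Theorem 1. Take $k=3$ and $\gamma=0$. Then $P=y^2-s$, $m_a=y_a$, $\eta^{ss}=-2$, and

$$F=-\frac{s^3}{12}+\sum_a\Big(s\,x_am_a-\frac{x_am_a^3}3+\frac{x_a^2}2\log x_a\Big)-\sum_{a<b}x_ax_b\log(m_a+m_b)+T. \tag{3.7}$$

Here $T$ counts properly colored triangulations with a weight $1/(m_a+m_b)$ per edge of type $(ab)$. The face weights $-1$ cancel, because the number of faces is even.

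Applying $\partial/\partial m_b$ marks an edge with one end of color $b$. A triangulation with $v$ vertices has $3v-6$ edges. When all the $m_a$ are equal to $m$, we thus have

$$\frac{\partial F}{\partial m_b}=(s-m^2)x_b-(2m)^{5-3D}H_b . \tag{3.8}$$

At $m=\frac12$ we also have $6(D-2)T=H-2\sum_{a<b}x_ax_b$.

Put $\partial^b=\partial/\partial m_b$ and $N=\sum_b\partial^b$, and write $F(\cdot,\cdot,\cdot)$ for the trilinear form $d^3F$. At $m=\frac12$, these two relations and (3.7) give

$$\begin{aligned}
F(D,\partial_a,\partial_b)&=\tfrac16(\partial_a\partial_bH+8\delta_{ab}-2), & F(N,N,\partial^b)&=-2x_b-4(3D-4)(3D-5)H_b,\\
F(D,\partial_a,\partial^b)&=-D\partial_aH_b, & F(N,N,\partial_b)&=-1+2(3D-2)\partial_bH,\\
F(D,N,\partial_b)&=-D\partial_bH, & F(\partial_a,N,\partial^b)&=-\delta_{ab}+2(3D-2)\partial_aH_b,\\
F(D,N,\partial^b)&=-x_b+2D(3D-5)H_b, & F(\partial_a,N,\partial_b)&=-\partial_a\partial_bH .
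\end{aligned}$$

Moreover $F(N,N,\partial_s)=0$, $F(D,N,\partial_s)=\sigma$ and $F(\partial_a,N,\partial_s)=1$.

Contract (2.9) with $(D,\partial_a,N,N)$. If $\Sigma_i$ denotes the product of the two entries of row $i$, summed over $b$, the result is $\Sigma_1+\Sigma_2-\Sigma_3-\Sigma_4+2\sigma=0$. Collecting terms gives

$$\begin{aligned}&-\tfrac43D\partial_aH+\tfrac83(\sigma-x_a)+\tfrac43(3D-4)(3D-5)(H-4H_a)\\&\quad+\sum_b\Big[\tfrac83(\partial_a\partial_bH)(3D-5)H_b+4(\partial_bH)(D\partial_aH_b)-4(D\partial_bH)(\partial_aH_b)\Big]=0,\end{aligned}$$

which is (2.4).

To prove uniqueness, denote homogeneous components by superscripts. The part of degree one of (2.4) determines $H^{(2)}$. Let $n\ge2$, and suppose that we know $H^{(i)}$ for $i\le n$ and all $H_b^{(j)}$ for $j<n$.

In degree $n$, the unknowns $H_b^{(n)}$ enter the quadratic terms only paired with $H^{(2)}$. Since $\partial_bH^{(2)}=2(\sigma-x_b)$, they contribute

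$$4(3n-5)\big(H^{(n)}-H_a^{(n)}\big)+6(n-2)\Big(\sigma\,\partial_aH^{(n)}+H_a^{(n)}-\partial_a\sum_bx_bH_b^{(n)}\Big).$$

The part of degree $n$ of (2.4) therefore reads

$$c_nH_a^{(n)}+\partial_a\Psi=G_a, \tag{3.9}$$

where the $G_a$ are known polynomials and

$$c_n=6(2n-3)(3n-4)\neq0,\qquad \Psi=nH^{(n+1)}+6(n-2)\sum_bx_bH_b^{(n)} .$$

Let $\Delta=\sum_b\partial_b$. Summing (3.9) over $a$ gives $\Delta\Psi=\sum_bG_b-c_nH^{(n)}$. Applying $\Delta$ to (3.9) then gives

$$\Delta H_a^{(n)}=\partial_aH^{(n)}+\frac1{c_n}\Big(\Delta G_a-\partial_a\sum_bG_b\Big).$$

Since $H_a^{(n)}$ vanishes at $x_a=0$, it is recovered as

$$H_a^{(n)}(x)=\int_0^{x_a}\big(\Delta H_a^{(n)}\big)(x_1-u,\dots,x_q-u)\,du .$$

Finally (3.9) yields $\Psi$, hence $H^{(n+1)}$. This proves Theorem 1. For fixed $q$, the recursion reaches order $n$ in polynomially many arithmetic operations. $\square$

As a check, set all $x_a=t$. By symmetry,

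$$H_b=\frac hq,\qquad \partial_aH=\sum_b\partial_aH_b=\frac{h'}q,\qquad \sum_b\partial_a\partial_bH=\frac{h''}q .$$

The last two terms of (2.4) cancel. Multiplying the rest by $q^2$ gives

$$qth''=2q^2(q-1)t+q(q-4)(20h-18th'+9t^2h'')+2h''(3th'-5h),$$

which is exactly Tutte's equation (2.3).

### 3.4. Differential equations in the size variable

We return to general $k$ and $\gamma$ and prove Theorem 3. The argument adapts the use of the Euler field in the theory of Frobenius manifolds [10]. Its aim is to express the fourth derivatives of $F$ through lower ones.

Give $x_a$, $m_a$, $s_\alpha$, $\gamma_a$ the degrees $k$, $1$, $k-\alpha$, $2-k$ respectively. Let $d_i$ be the degree of $\theta_i$, and let $\mathcal E$ be the Euler vector field of this grading, including its $\gamma$ components.

An edge weight has degree $2-k$, and the weight of a $d$-gon has degree $k-d$. By Euler's relation, the weight of every planar map has degree $2k$. The other terms of (2.8) have the same degree, apart from the logarithms. Hence

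$$\mathcal EF_{ij}=(2k-d_i-d_j)F_{ij}+\text{const}.$$

Set $\mathcal U=\eta^{-1}(\mathcal EF_{ij})_{i,j}$ and $\mathsf d=\mathrm{diag}(d_i)$. Since $\eta_{ij}\ne0$ implies $d_i+d_j=k+1$, we get

$$\frac{\partial\,\mathcal U}{\partial\theta_l}=rC_l+[\mathsf d,C_l]. \tag{3.10}$$

The Lemma allows variations of $\gamma$, so $\mathcal U$ is diagonal in the same basis as the $C_l$. Call its eigenvalues $u_c$. A commutator with a diagonal matrix has zero diagonal, so the diagonal entries of (3.10) in this basis read

$$\frac{\partial u_c}{\partial\theta_l}=r\,\frac{\ell_c(\partial/\partial\theta_l)}{\ell_c(e)} .$$

The $\ell_c$ are independent, so the $u_c$ are distinct. All components $\ell_c(e)$ of $e$ are nonzero, so the vectors $e,\ \mathcal Ue,\ \mathcal U^2e,\dots$ span the whole space.

Now let $\Gamma=\partial C_j/\partial\theta_l$. The vector $C_je=\partial/\partial\theta_j$ is constant, and $[\mathcal U,C_j]=0$. Differentiating these relations gives

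$$\Gamma e=0,\qquad [\mathcal U,\Gamma]=\big[C_j,\ rC_l+[\mathsf d,C_l]\big].$$

These equations determine $\Gamma\,\mathcal U^ne$ by induction on $n$. So $\Gamma$ is a rational function of the entries of $\mathcal U$ and of the $C_l$. By (3.10), the field generated by these entries and the $\gamma_a$ is then stable under all $\partial/\partial\theta_l$.

The third derivatives of $F-T$ are rational in $x,y,s,\gamma$. It follows that the $x_a$ and the $x$-derivatives of $T$ of all orders lie in a single finitely generated field $\mathbb Q(\phi_1,\dots,\phi_n)$.

The coefficients of $T$ are polynomials in $y$, $s$, $w$ and the $1/P[y_a,y_b]$. The substitution (2.5), together with $x_a\to tx_a$ and any specialization of the weights, is therefore a ring homomorphism on such series. A homomorphism cannot increase the transcendence degree, since algebraically independent images have algebraically independent preimages. The $t$-derivatives of the Potts series thus lie in a field of finite transcendence degree, so they are algebraically dependent.

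Rooting amounts to differentiating with respect to a common edge weight. By (2.5), this is a linear combination of first derivatives in $y,s,w$. Any such derivation $\delta$ commutes with the $\partial_a$, so all $x$-derivatives of $\delta T$ lie in $\mathbb Q(\phi_1,\dots,\phi_n,\delta\phi_1,\dots,\delta\phi_n)$. The same argument applies. $\square$

## 4. Discussion and conclusion

We have obtained one system, (2.4), which contains both the tricoloring problem of Refs. [1,2] and Tutte's equation. For $k$-gonal tessellations, Theorems 2 and 3 remove the restriction of Ref. [2] to cyclic colorings. Compared with the theorem of Ref. [6] on triangulations, Theorem 3 adds magnetic fields, color-dependent couplings and arbitrary bounded face degrees.

For equal weights, Theorem 3 also holds with $q$ an indeterminate, as in Ref. [6]. To see this, restrict $F$ to the locus where $x_a,m_a,\gamma_a$ do not depend on $a$. This leaves $k$ variables $\theta$, with $\eta_{xm}=q$, and the coefficients of $F$ are polynomials in $q$. By symmetry, $\mathcal U$ and the $C_l$ with $l$ tangent to the locus preserve its tangent space. The commutation relations and (3.10) therefore hold for the restricted matrices at every positive integer $q$, hence identically in $q$. The determinant of $e,\mathcal Ue,\dots,\mathcal U^{k-1}e$ is nonzero at $q=1$, hence for indeterminate $q$. The rest of Section 3.4 is unchanged.

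The decomposition (3.4) is close in spirit to Givental's construction of solutions of the WDVV equations from simpler ones [15]. It involves cancellations and is not a bijection. Since (2.9) compares two ways of splitting four marks between two maps, a bijective proof in the manner of Ref. [2] would be of interest. We have not treated unbounded face degrees, nor the critical behavior at unequal weights.

## Appendix A. Third derivatives of the external field matrix model

We show that $d^3K$ is a sum of $r-1$ cubes for generic $s$. The rational parametrization below is known [12], and residue formulas such as (A.8) are standard in the theory of Whitham hierarchies [16]. We give a derivation because we need the formula in the precise variables $(\rho,s)$.

We first take $\rho=\sum_in_i\delta_{\lambda_i}$, with generic points $\lambda_i=P(y_i)$ and formal masses $n_i$.

**The loop equation.** Let $\Pi_i$ project on the eigenspace of $\Lambda$ with eigenvalue $\lambda_i$. Let $W_i(y)$ be the planar part of $\hbar\langle\mathrm{Tr}\,\Pi_i(y-X)^{-1}\rangle$ in the integral over $X$. Integration by parts with $\delta X=\Pi_i(y-X)^{-1}$ shows that

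$$\Big(P(y)-\lambda_i-\sum_jW_j(y)\Big)W_i(y)\quad\text{is a polynomial in } y. \tag{A.1}$$

The series $W_i$ vanishes at $n=0$. Its coefficients are rational in $y$, with poles only at the $y_j$, and $W_i=n_i/y+O(y^{-2})$.

These properties determine $W_i$. At the first order where two solutions differ, the difference times $P(y)-\lambda_i$ is a polynomial. The difference is then a multiple of $1/(y-y_i)$, and the behavior at infinity forces it to vanish.

To construct the solution, define $Y$, $Q$ and the $\xi_i$ by

$$Y(z)=z+\sum_i\frac{n_i}{Q'(\xi_i)(z-\xi_i)},\qquad Q(z)=\big(P(Y(z))\big)_+,\qquad Q(\xi_i)=\lambda_i . \tag{A.2}$$

These equations are solved by iteration from $Q=P$ and $\xi_i=y_i$. The product of $y-Y(z)$ over the roots of $Q(z)=\lambda$ is rational in $\lambda$. Its poles and its growth at infinity give

$$\prod_{Q(z)=\lambda}\big(y-Y(z)\big)=A(y)-\lambda-\sum_i\frac{A_i(y)}{\lambda-\lambda_i},\qquad A_i(y)=n_i{\prod_{z'}}\big(y-Y(z')\big), \tag{A.3}$$

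where $A$ is a polynomial and $z'$ runs over the roots of $Q=\lambda_i$ other than $\xi_i$.

Let $z=Y^{-1}(y)$, expanded in the masses, and set

$$W_i=\frac{A_i(y)}{Q(z)-\lambda_i}=\frac{n_i}{z-\xi_i}\prod_{z'}\frac{Y(z)-Y(z')}{z-z'} .$$

The last expression has the required poles and behavior at infinity. Taking $\lambda=Q(z)$ in (A.3) gives $\sum_iW_i=A(y)-Q(z)$. As $Q(z)=P(y)+O(1/y)$, this forces $A=P$, and (A.1) follows.

**First derivatives.** Let $\Phi(\lambda)=\delta K/\delta\rho(\lambda)$. Then

$$n_i\Phi'(\lambda_i)=\frac{\partial K}{\partial\lambda_i}=[y^{-2}]\,W_i=-n_i\sum_{z'}Y(z').$$

The coefficient of $y^{r-1}$ in (A.3) gives $\sum_{Q(z)=\lambda}Y(z)=\sum_jn_j/(\lambda-\lambda_j)$. Let $\xi(\lambda)$ be the root of $Q(\xi)=\lambda=P(y)$ that reduces to $y$ at $n=0$. Dividing by $n_i$ and then setting this mass to zero, we find

$$\Phi'(\lambda)=Y(\xi)-\sum_j\frac{n_j}{\lambda-\lambda_j}. \tag{A.4}$$

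From now on put $B_\alpha=(Q^{\alpha/r})_+$ and $B_i=\log(z-\xi_i)$. Capital indices stand for either $s_\alpha$ or $n_i$. By (A.2), $Y=\mathcal L'(Q)+O(1/Q)$ at infinity. Hence $YQ'$ has a primitive

$$\Theta=\frac rk\,(Q^{k/r})_++\sum_\alpha s_\alpha B_\alpha+\sum_in_iB_i=\mathcal L(Q)+\frac{\sum_in_i}r\log Q+O(1/z).$$

Let $\bar\partial_I=\partial_I-(\partial_IQ/Q')\,\partial_z$ be the derivative at fixed value of $Q(z)$. Then

$$\bar\partial_I\Theta=\partial_I\Theta-Y\partial_IQ=B_I . \tag{A.5}$$

Indeed, $\bar\partial_I\Theta-B_I$ is rational in $z$ and vanishes at infinity. Its possible poles at the $\xi_j$ cancel, because $Q(\xi_j)=\lambda_j$ is fixed.

We claim that

$$\Phi(\lambda)=\Theta(\xi)-\sum_jn_j\log(\lambda-\lambda_j). \tag{A.6}$$

By (A.4), the two sides differ by a quantity independent of $\lambda$. They agree at $n=0$. By (A.5), the $n_j$-derivative of the right side is $\log(\xi-\xi_j)-\log(\lambda-\lambda_j)$. So the two sides also agree at first order, by (3.3), and the higher orders of the right side vanish as $y\to\infty$.

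It remains to see that $K_v\to0$ when one argument $y$ tends to infinity. Suppose the corresponding vertex meets $\epsilon$ distinct edges and $\phi$ distinct faces. The duals of these edges connect these faces. They can form a tree only if the walk around the vertex crosses each edge twice, that is, if all the edges are loops. This is impossible for $v\ge3$, so $\phi\le\epsilon$. Each of the edges has weight $O(y^{1-r})$ and each of the faces $O(y^{r-2})$, so the weight of the map tends to zero. This proves (A.6).

**Third derivatives.** Let $c$ run over the $r-1$ zeros of $Q'$. Differentiating (A.5) in $z$ at $c$ gives $\partial_LQ(c)=-B_L'(c)/Y'(c)$. The function $\bar\partial_LB_J$ is rational, vanishes at infinity and has poles only at the points $c$. Therefore

$$\bar\partial_LB_J=\sum_c\frac{B_J'(c)B_L'(c)}{Y'(c)Q''(c)\,(z-c)} . \tag{A.7}$$

By (A.5) and (A.6), the value of (A.7) at $z=\xi_i$ is $\partial_{n_i}\partial_J\partial_LK$. Since $1/(\xi_i-c)=-B_i'(c)$, we obtain

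$$\partial_I\partial_J\partial_LK=-\sum_c\frac{B_I'(c)B_J'(c)B_L'(c)}{Y'(c)Q''(c)} \tag{A.8}$$

whenever one of the indices is a mass.

For the remaining case, define

$$\Omega_{\alpha\beta}=-[z^{-1}]\,\big(B_\beta-Q^{\beta/r}\big)\,\partial_zQ^{\alpha/r}.$$

This residue may be computed in the variable $Q^{1/r}$, so it may be differentiated at fixed $Q$. By (A.7), $\partial_L\Omega_{\alpha\beta}$ equals the right side of (A.8) with indices $(\alpha,\beta,L)$. At $n=0$, the symmetry of this expression shows that (2.7) is integrable.

By the case already proved, $\partial_{s_\alpha}\partial_{s_\beta}K-\Omega_{\alpha\beta}$ does not depend on the masses. At $n=0$ its $s$-derivatives vanish, by (2.7). Hence (A.8) holds for all indices. In other words,

$$d^3K=-\sum_c\frac1{Y'(c)Q''(c)}\Big(\int\frac{d(\delta\rho)(\lambda)}{c-\xi(\lambda)}+\sum_\alpha B_\alpha'(c)\,\delta s_\alpha\Big)^3 . \tag{A.9}$$

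Finally we remove the assumption on $\rho$. By (A.2), each of $Q$, $c$, $Y'(c)$ and $\xi$ is a series of multiple integrals against $\rho$. The kernels are rational in their arguments $y_i$, and are singular only where some $P'(y_i)$ vanishes. Since (A.9) holds for any number of atoms, extracting the coefficient of $n_1\cdots n_v$ turns it into identities between symmetric kernels. Like the kernels in (3.3), these are regular when arguments coincide. Expanding them around the points $\lambda_a^0$ gives (A.9) as an identity of power series in the moments $p_{a,j}$, as needed in Section 3.2.

## References

[1] P. Di Francesco, B. Eynard and E. Guitter, *Coloring random triangulations*, Nucl. Phys. **B516** (1998) 543.

[2] J. Bouttier, P. Di Francesco and E. Guitter, *Counting colored random triangulations*, arXiv:cond-mat/0206452.

[3] W. T. Tutte, *Chromatic solutions II*, Canad. J. Math. **34** (1982) 952; *Chromatic sums revisited*, Aequationes Math. **50** (1995) 95.

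[4] V. A. Kazakov, *Exactly solvable Potts models, bond- and tree-like percolation on dynamical (random) planar lattice*, Nucl. Phys. B Proc. Suppl. **4** (1988) 93.

[5] J.-M. Daul, *Q-states Potts model on a random planar lattice*, arXiv:hep-th/9502014; P. Zinn-Justin, *The dilute Potts model on random surfaces*, J. Stat. Phys. **98** (2000) 245; G. Borot, J. Bouttier and E. Guitter, *Loop models on random maps via nested loops: case of domain symmetry breaking and application to the Potts model*, arXiv:1207.4878.

[6] O. Bernardi and M. Bousquet-Mélou, *Counting coloured planar maps: differential equations*, arXiv:1507.02391.

[7] M. Bousquet-Mélou and H. Notarantonio, *The 3-state Potts model on planar triangulations: explicit algebraic solution*, arXiv:2510.08414.

[8] M. Bousquet-Mélou and A. Elvey Price, *The generating function of planar Eulerian orientations*, J. Combin. Theory Ser. A **172** (2020) 105183.

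[9] D. V. Boulatov and V. A. Kazakov, *The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents*, Phys. Lett. **B186** (1987) 379.

[10] B. Dubrovin, *Geometry of 2D topological field theories*, arXiv:hep-th/9407018.

[11] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. **147** (1992) 1.

[12] R. Belliard, S. Charbonnier, B. Eynard and E. Garcia-Failde, *Topological recursion for generalised Kontsevich graphs and r-spin intersection numbers*, arXiv:2105.08035.

[13] J. Ambjørn, J. Jurkiewicz and Yu. Makeenko, *Multiloop correlators for two-dimensional quantum gravity*, Phys. Lett. **B251** (1990) 517; B. Eynard, *Counting Surfaces*, Birkhäuser (2016), Chapter 3.

[14] L. Chekhov, A. Marshakov, A. Mironov and D. Vasiliev, *DV and WDVV*, arXiv:hep-th/0301071.

[15] A. Givental, *Symplectic geometry of Frobenius structures*, arXiv:math/0305409.

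[16] I. Krichever, *The τ-function of the universal Whitham hierarchy, matrix models and topological field theories*, Comm. Pure Appl. Math. **47** (1994) 437.
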